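\documentclass[a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\HN}{\mathbf{HN}}
\newcommand{\HP}{\mathbf{HP}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

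\title[The growth of Borel cocycles]{The growth of Borel cocycles and an optimal Milnor--Wood inequality uniform in the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The measurable cohomology of $\SL(n,\C)$ is generated by the Borel classes $b_k$, of degree $2k-1$. These classes are now known to be bounded for each $n$. We determine their size uniformly in $n$. We show that $b_k$ is represented by a continuous cocycle whose value on a simplex of diameter $\Lambda\geq 1$ is at most $C_k\,n\,\Lambda^k$, where $C_k$ depends only on $k$. Integration of the invariant form gives the exponent $2k-1$, and the exponent $k$ is optimal. As a consequence we find the exact growth of every stable class of $\SL(n,\R)$ and $\SL(n,\C)$, and we obtain an inequality of Milnor--Wood type, of optimal order, for flat bundles of arbitrary rank over manifolds of any odd dimension. The proof expresses the Borel invariants of all representations of a group through the Fredholm determinant of a single operator with very rapidly decaying singular values.
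\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semisimple Lie group with finite center and let $H^*_m(G)$ be its measurable cohomology with real coefficients, which agrees with its continuous cohomology \cite{AM}. A class in $H^*_m(G)$ assigns numerical invariants to representations into $G$, and an estimate for a cocycle in the class is an inequality for these invariants. Bucher and Savini \cite{BS} constructed cocycles on Furstenberg boundaries and used their growth to study the comparison map $H^*_{m,b}(G)\rightarrow H^*_m(G)$ in degree three, in particular for $\SL(3,\R)$ and $\SL(3,\C)$. The two qualitative questions on this map, due to Dupont and Monod, have since been answered by Kupers, Rudenko and Sierra: it is always surjective \cite{KRSsurj}, and it is not injective for $\SL(3,\C)$ in degree five \cite{KRSinj}.

The quantitative question of how small a cocycle can be is much less understood. For families of groups of growing rank, sharp answers are known for the K\"ahler class in degree two \cite{DT,CO}, for the Euler class \cite{BM}, and for the Borel class in degree three \cite{BBI,DlC}. In this paper we give an answer, uniform in the rank, for the Borel classes of all degrees.

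\subsection{Cocycles of minimal growth}
On the space of positive definite Hermitian $n\times n$ matrices consider the real invariant form
$$\omega_k=i^{\,k-1}\tr\big((h^{-1}dh)^{2k-1}\big).$$
By the van Est isomorphism it defines the \emph{Borel class} $b_k\in H^{2k-1}_m(\GL(n,\C))$. We call $k$ its \emph{weight} and keep the same notation for its restrictions. Recall from \cite{Borel} that $H^*_m(\SL(n,\C))$ is the exterior algebra on $b_2,b_3,\dots,b_n$, and that for odd $n$ the algebra $H^*_m(\SL(n,\R))$ is the exterior algebra on $b_3,b_5,\dots,b_n$.

For $g\in\GL(n,\C)$ with singular values $s_1(g),\dots,s_n(g)$ we set
$$\ell(g)=\max_i|\log s_i(g)|,\qquad \ell_k(g)=\Big(\sum_{i=1}^n|\log s_i(g)|^k\Big)^{1/k}.$$
For a tuple $\sigma=(g_0,\dots,g_d)$ we denote by $\diam\sigma$ and $\diam_k\sigma$ the maxima of $\ell(g_i^{-1}g_j)$ and $\ell_k(g_i^{-1}g_j)$, respectively.

Integrating $\omega_k$ over geodesic simplices produces a cocycle of size at most $C_k\,n\,(\diam\sigma)^{2k-1}$. The exponent is the degree, as one expects from the volume of a simplex. Our main result is that the degree can be replaced by the weight.

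\begin{thm}\label{thm cocycle}
For every $k\geq 2$ there is a constant $C_k$ with the following property. For every $n$, the class $b_k\in H^{2k-1}_m(\SL(n,\C))$ is represented by a continuous alternating invariant cocycle $c:\SL(n,\C)^{2k}\rightarrow\R$ such that
$$|c(\sigma)|\leq C_k\big(n+(\diam_k\sigma)^k\big)\leq C_k\,n\,\big(1+(\diam\sigma)^k\big)$$
for all $\sigma$.
\end{thm}

The exponent cannot be lowered, and in fact Theorem \ref{thm cocycle} determines the growth of all stable classes. Let $\K$ be $\R$ or $\C$. Let $\mathcal{A}_\K$ be the real exterior algebra on generators $x_k$ of degree $2k-1$ and weight $k$, where $k\geq 2$, and $k$ is odd if $\K=\R$. The weight of a monomial is the sum of the weights of its factors. For $P\in\mathcal{A}_\K$ let $P_n\in H^*_m(\SL(n,\K))$ be the class obtained by substituting $b_k/n$ for $x_k$. This normalization makes the classes $P_n$ compatible with the diagonal embeddings $\SL(n,\K)\rightarrow\SL(mn,\K)$.

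\begin{thm}\label{thm growth}
Let $P\in\mathcal{A}_\K$ be nonzero and homogeneous of positive degree, and let $w$ be the largest weight of a monomial of $P$.
\begin{enumerate}
\item There is a constant $C$ such that every $P_n$ is represented by a continuous cocycle $c_n$ with $|c_n(\sigma)|\leq C(1+\diam\sigma)^w$.
\item Let $f$ be a nondecreasing function such that every $P_n$ is represented by a continuous cocycle $c_n$ with $|c_n(\sigma)|\leq f(\diam\sigma)$. Then
$$\liminf_{t\rightarrow\infty}f(t)/t^w>0.$$
\end{enumerate}
\end{thm}

\subsection{Representations and Fredholm determinants}
Let $M$ be a closed connected oriented manifold of dimension $2k-1$ and let $S$ be a finite generating set of $\pi_1(M)$. We write $B_M(n,\Lambda)$ for the supremum of $|\langle\rho^*b_k,[M]\rangle|$ over all representations $\rho:\pi_1(M)\rightarrow\GL(n,\C)$ with $\ell(\rho(s))\leq\Lambda$ for every $s\in S$.

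\begin{thm}\label{thm MW}
Let $k\geq 2$.
\begin{enumerate}
\item There is a constant $C$, depending only on $M$ and $S$, such that for every $n$ and every $\rho:\pi_1(M)\rightarrow\GL(n,\C)$ we have
$$|\langle\rho^*b_k,[M]\rangle|\leq C\Big(n+\sum_{s\in S}\ell_k(\rho(s))^k\Big).$$
In particular $B_M(n,\Lambda)=O(n\Lambda^k)$ for $\Lambda\geq1$.
\item There are $M$, $S$ and constants $c,\Lambda_0>0$ such that $B_M(n,\Lambda)\geq c\,n\Lambda^k$ whenever $\Lambda_0\leq\Lambda\leq n^{1/(k-1)}$.
\end{enumerate}
\end{thm}

The lower bounds in Theorems \ref{thm growth} and \ref{thm MW} come from symmetric powers of a fixed representation, and they are elementary. For such families the order $n\Lambda^k$ can also be read from the Toeplitz expansions of Bismut, Ma and Zhang \cite{BMZ}. The content of the theorems is that no other sequence of representations does better. We deduce this from an exact formula.

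\begin{dfn}\label{dfn ideal}
For $j\geq 1$ let $\J_j$ be the set of compact operators $T$ on a separable Hilbert space whose singular values satisfy $s_i(T)\leq C\exp(-c\,i^{1/j})$ for some constants $C,c>0$.
\end{dfn}

\begin{thm}\label{thm det}
Let $k\geq2$, let $\Gamma$ be a group and let $\alpha\in H_{2k-1}(\Gamma,\Z)$. There are a real number $a\neq0$ and a finite sum
$$U=1+\sum_{g\in\Gamma}g\otimes T_g,\qquad T_g\in\J_{k-1},$$
having an inverse of the same form, such that
$$\log\Big|\det\Big(1+\sum_{g\in\Gamma}\rho(g)\otimes T_g\Big)\Big|=a\,\langle\rho^*b_k,\alpha\rangle$$
for every $n$ and every representation $\rho:\Gamma\rightarrow\GL(n,\C)$.
\end{thm}

This explains the exponent. An operator in $\J_{k-1}$ has $O(\Lambda^{k-1})$ singular values larger than $e^{-\Lambda}$. So only $O(n\Lambda^{k-1})$ factors of the determinant matter, and each of them has size at most $e^{O(\Lambda)}$.

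That regulators are higher analogues of Fredholm determinants is an idea of Connes and Karoubi \cite{CK}. We also rely on the periodicity of the algebraic $K$-theory of operator ideals, as developed by Wodzicki, Cuntz, Thom and Corti\~nas \cite{Wod,CuT,CoT} and applied to group rings by Yu \cite{Yu}. Schatten ideals are too large for our purpose, since trace class coefficients give no polynomial bound in $\Lambda$. We will realize the $j$-th power of the Bott class in the much smaller ideal $\J_j$.

\begin{rem}
The cocycle of Theorem \ref{thm cocycle} is obtained from Theorem \ref{thm det} by duality. In contrast with the cocycles of \cite{BS} and \cite{BBI}, it is not given by a closed formula.
\end{rem}

\subsection{Gromov norms}
We write $\|b_k\|_n$ for the Gromov norm of $b_k\in H_m^{2k-1}(\SL(n,\C))$, which is finite by \cite{KRSsurj}. The following observation shows that the linear dependence on $n$ in Theorem \ref{thm cocycle} cannot come from a bound on this norm.

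\begin{prop}\label{prop norm}
For every $k\geq 2$ there is $c_k>0$ such that $\|b_k\|_n\geq c_k\,n^{(2k-1)/(k-1)}$ for all $n\geq k$.
\end{prop}

\begin{conj}\label{conj}
For fixed $k$ we have $\|b_k\|_n=O(n^{(2k-1)/(k-1)})$.
\end{conj}

For $k=2$ this holds by the theorem of Bucher, Burger and Iozzi \cite{BBI}, according to which $\|b_2\|_n$ is proportional to $n(n^2-1)$. For every $k$, Theorem \ref{thm cocycle} gives the conjectured bound on all simplices of diameter $O(n^{1/(k-1)})$, which is the range where the lower bound is produced. We do not know how to treat larger simplices, and Conjecture \ref{conj} remains open for $k\geq3$.

\subsection*{Plan of the paper}
Section \ref{sec Borel} contains the elementary properties of the Borel classes and all the lower bounds. In Section \ref{sec Bott} we construct the Bott classes with coefficients in $\J_j$. Theorem \ref{thm det} is proved in Section \ref{sec det}. In Section \ref{sec ineq} we derive the upper bounds: for a fixed manifold in Subsection \ref{sub fixed}, for arbitrary cycles in Subsection \ref{sub cycles}, and for cocycles in Subsection \ref{sub cocycle}.

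\section{Borel classes and symmetric powers}\label{sec Borel}

\subsection{Elementary properties}
The functions $\ell$ and $\ell_k$ are invariant under inversion and under left and right multiplication by unitary matrices. They are also subadditive. Indeed, by Horn's inequalities the decreasingly ordered vector $(\log s_i(gh))_i$ is majorized by $(\log s_i(g)+\log s_i(h))_i$.

Restricting $\omega_k$ to block diagonal matrices shows that the Borel class is \emph{additive}:
\begin{equation}\label{eq additive}
(\rho\oplus\rho')^*b_k=\rho^*b_k+\rho'^*b_k .
\end{equation}
In particular it is compatible with the inclusions $\GL(n,\C)<\GL(n+1,\C)$.

Fix $N\geq k$ and let $\pi_m$ be the $m$-th symmetric power of the standard representation of $\GL(N,\C)$. It has dimension $n_m=\binom{m+N-1}{N-1}$. We write it in the orthonormal basis of normalized monomials, so that it sends unitary matrices to unitary matrices and real matrices to real matrices. Then
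\begin{equation}\label{eq length}
\ell(\pi_m(g))=m\,\ell(g).
\end{equation}

\begin{lem}\label{lem sym}
We have $\pi_m^*b_k=\mu_k(m)\,b_k$, where
$$\mu_k(m)=\sum_{l=1}^m l^{k-1}\binom{m-l+N-1}{N-1}.$$
In particular $\mu_k(m)/(n_mm^k)$ is positive for all $m\geq 1$ and has a positive limit as $m\rightarrow\infty$.
\end{lem}

\begin{proof}
An invariant form on the space of positive Hermitian matrices is determined by its value at the identity, which we extend to a complex multilinear form on $\mathfrak{gl}(N,\C)$. Up to a constant depending only on $k$, the form $\pi_m^*\omega_k$ is then the image of the invariant polynomial $A\mapsto\tr(d\pi_m(A)^k)$ under the Cartan map $Q\mapsto Q(\theta,[\theta,\theta],\dots,[\theta,\theta])$, where $\theta$ is the Maurer--Cartan form. The Cartan map vanishes on products of invariant polynomials of positive degrees \cite[Chapter VI]{GHV}. Writing $p_r=\tr(A^r)$, we have
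$$\sum_{m\geq0}t^m\tr\pi_m(e^A)=\exp\Big(\sum_{l\geq1}\frac{t^l}{l}\tr e^{lA}\Big)=(1-t)^{-N}\exp\Big(\sum_{r\geq1}\frac{p_r}{r!}\sum_{l\geq1}l^{r-1}t^l\Big).$$
Hence $\tr(d\pi_m(A)^k)=\mu_k(m)p_k$ modulo products, which proves the formula. Finally, $\mu_k(m)/m^{N+k-1}$ converges to $\frac{1}{(N-1)!}\int_0^1x^{k-1}(1-x)^{N-1}dx$.
\end{proof}

\subsection{Proof of the lower bounds}
The group $\SL(N,\K)$ has a cocompact lattice, and by transfer its cohomology injects into that of the lattice. Thus every nonzero class in $H^*_m(\SL(N,\K))$ is nonzero on some integral cycle of the underlying discrete group.

\begin{proof}[Proof of Theorem \ref{thm growth}(2)]
Choose an odd $N$ larger than the indices of the generators occurring in $P$. By Lemma \ref{lem sym}, the classes $m^{-w}\pi_m^*P_{n_m}$ converge in $H^*_m(\SL(N,\K))$. The limit is obtained from the part of $P$ of weight $w$ by substituting for each $x_k$ a positive multiple of $b_k$, so it is nonzero. Let $z$ be a cycle on which it does not vanish and let $D>0$ bound the diameters of the simplices of $z$. By \eqref{eq length}, for some $c>0$ and all large $m$,
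$$c\,m^w\leq|\langle P_{n_m},(\pi_m)_*z\rangle|\leq\|z\|_1\,f(mD).$$
Since $f$ is nondecreasing, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm MW}(2) and Proposition \ref{prop norm}]
Take $N=k$. By Thom's theorem on the realization of rational homology classes, there are $M$ and $\rho_0:\pi_1(M)\rightarrow\SL(k,\C)$ with $v=|\langle\rho_0^*b_k,[M]\rangle|>0$. Choose $\Lambda_0\geq2$ with $\ell(\rho_0(s))\leq\Lambda_0$ for $s\in S$. Given $\Lambda_0\leq\Lambda\leq n^{1/(k-1)}$, put $m=\lfloor\Lambda/\Lambda_0\rfloor$. Then $n_m\leq(m+1)^{k-1}\leq\Lambda^{k-1}\leq n$. Let $\rho:\pi_1(M)\rightarrow\SL(n,\C)$ be the sum of $\lfloor n/n_m\rfloor$ copies of $\pi_m\circ\rho_0$ and of a trivial representation. We have $\ell(\rho(s))\leq\Lambda$, and \eqref{eq additive} and Lemma \ref{lem sym} give
$$|\langle\rho^*b_k,[M]\rangle|\geq\frac{n}{2n_m}\,\mu_k(m)\,v\geq c\,n\Lambda^k .$$
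This proves Theorem \ref{thm MW}(2). The left-hand side is at most $\|b_k\|_n$ times the $\ell^1$-norm of a fixed fundamental cycle of $M$. Taking $\Lambda=n^{1/(k-1)}$ proves Proposition \ref{prop norm} for $n\geq\Lambda_0^{k-1}$. For the finitely many other $n\geq k$, the sum of $\rho_0$ and a trivial representation shows that $\|b_k\|_n>0$.
\end{proof}

\section{Bott classes with small singular values}\label{sec Bott}

\subsection{The ideals $\J_j$}
For a compact operator $T$ let $\nu_T(t)$ be the number of its singular values which exceed $e^{-t}$. Then $T\in\J_j$ if and only if $\nu_T(t)=O(t^j)$ as $t\rightarrow\infty$. We have
$$\nu_{T+T'}(t)\leq\nu_T(t+1)+\nu_{T'}(t+1),\qquad\nu_{T\otimes T'}(t)\leq\nu_T(t+C)\,\nu_{T'}(t+C),$$
where $C$ depends on the norms of $T$ and $T'$. Hence $\J_j$ is a two-sided ideal of the algebra $\mathcal{B}$ of bounded operators, it is contained in the ideal $\mathcal{L}$ of trace class operators, and the tensor product of $j$ elements of $\J_1$ lies in $\J_j$.

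We write $\J_j^+\subset\mathcal{L}^+$ for the algebras obtained by adjoining a unit, and $\varepsilon:\mathcal{L}^+\rightarrow\C$ for the augmentation. The operator trace is extended to a trace on $\mathcal{L}^+$ by $\Tr(1)=0$.

We use the algebraic $K$-groups $K_m$, $m\in\Z$, and their products. We refer to \cite{Weibel} for the following two theorems of Bass. First, excision holds in degrees $m\leq0$. Second, for every ring $R$,
\begin{equation}\label{eq Bass}
K_m(R[z^{\pm1}])=\operatorname{im}K_m(R[z])+\operatorname{im}K_m(R[z^{-1}])+K_{m-1}(R)\cdot z,
\end{equation}
where $z$ is viewed as an element of $K_1(\Z[z^{\pm1}])$.

An idempotent matrix $e$ over $\mathcal{L}^+[z_1^{\pm1},\dots,z_{2j}^{\pm1}]$ is a smooth function on the torus $\mathbb{T}^{2j}$, and we put
$$\deg(e)=\frac{1}{j!\,(2\pi i)^j}\int_{\mathbb{T}^{2j}}\Tr\big(e\,(de)^{2j}\big).$$
This defines a homomorphism on $K_0$. A class in $K_0(\mathcal{L}[z_1^{\pm1},\dots,z_{2j}^{\pm1}])$ determines a class in the topological $K$-group $K^0(\mathbb{T}^{2j})$. By Chern--Weil theory its degree is, up to sign, the integral of the Chern character of the latter.

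\subsection{The Hardy projection as a Laurent polynomial}

\begin{lem}\label{lem Hardy}
There is a class $\xi\in K_0(\J_1[z_1^{\pm1},z_2^{\pm1}])$ of degree $\pm1$.
\end{lem}

\begin{proof}
We work on $L^2([0,1])$. For $\theta\in[0,1]$ let $P(\theta)$ be the orthogonal projection onto the closed span of the functions $e^{2\pi i(l+\theta)x}$, $l=0,1,2,\dots$ It is conjugate to $P(0)$ by multiplication by $e^{2\pi i\theta x}$, so it is norm continuous in $\theta$. The difference $P(0)-P(1)$ is the projection onto the constants.

The operator $P(\theta)$ is the strong limit, as $\delta\downarrow0$, of the operators with kernel $\Phi_\theta(x-y+i\delta)$, where
$$\Phi_\theta(t)=\frac{e^{2\pi i\theta t}}{1-e^{2\pi it}}=\sum_{a=-1}^{1}\frac{i\,e^{2\pi ia\theta}}{2\pi(t-a)}+R_\theta(t)$$
and $R_\theta$ is holomorphic in the disc $|t|<2$. Since $|x-y|\leq1$, the Taylor polynomials of $R_\theta$ approximate the operator with kernel $R_\theta(x-y)$ by operators of rank at most $r$ with error $O((2/3)^r)$. So this operator lies in $\J_1$. The operators with kernel $i/(2\pi(x-y-a+i\delta))$ converge strongly to a bounded operator $P_a$, namely the compression to $L^2([0,1])$ of the Fourier multiplier $\mathbf{1}_{\{\eta>0\}}e^{-2\pi ia\eta}$ on $L^2(\R)$. Therefore
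$$P(\theta)\equiv p(e^{2\pi i\theta})\pmod{\J_1},\qquad\text{where }p(z)=P_{-1}z^{-1}+P_0+P_1z.$$
It follows that $p(z)^2-p(z)\in\J_1$ for all $z$ on the unit circle. By interpolation, all coefficients of this Laurent polynomial lie in $\J_1$. Thus $p$ is an idempotent of $(\mathcal{B}/\J_1)[z^{\pm1}]$, and
$$F(z_1,z_2)=z_2\,p(z_1)+1-p(z_1)$$
is a unit of $(\mathcal{B}/\J_1)[z_1^{\pm1},z_2^{\pm1}]$. Let $\xi$ be the image of its class under the boundary map from $K_1$ to $K_0$.

By naturality of the boundary map, the class of $\xi$ in $K^0(\mathbb{T}^2)$ is the index of the family $F$ of Fredholm operators. Over the cylinder $[0,1]\times\mathbb{T}$, this family agrees modulo compact operators with the continuous family of unitaries $z_2P(\theta)+1-P(\theta)$. Its values at $\theta=0$ and $\theta=1$ differ by the operator which is multiplication by $z_2$ on the constants and the identity on their orthogonal complement. So the index is, up to sign, the reduced class of the line bundle with clutching function $z_2$, whose Chern number is $\pm1$.
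\end{proof}

\begin{prop}\label{prop Bott}
For every $j\geq1$ there is a class $\gamma_j\in K_{-2j}(\J_j^+)$ such that the product $\gamma_j\cdot z_1\cdots z_{2j}$ has degree $\pm1$.
\end{prop}

\begin{proof}
The external product of $j$ copies of $\xi$ lies in $K_0(\J_1^{\otimes j}[z_1^{\pm1},\dots,z_{2j}^{\pm1}])$. Let $\xi_j$ be its image in $K_0(\J_j^+[z_1^{\pm1},\dots,z_{2j}^{\pm1}])$. It has degree $\pm1$, because the topological Chern character is multiplicative. Applying \eqref{eq Bass} to one variable after the other, we write $\xi_j$ as $\gamma_j\cdot z_1\cdots z_{2j}$ plus a sum of classes in each of which some variable occurs only with nonnegative, or only with nonpositive, exponents. Such a class extends smoothly over the product of a disc with $\mathbb{T}^{2j-1}$, so its degree is zero by Stokes' theorem.
\end{proof}

\section{The regulator as a determinant}\label{sec det}

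Composing the Hurewicz map of $B\GL(\C)^+$ with the evaluation of $b_k$ gives Borel's regulator
$$\reg_k:K_{2k-1}(\C)\longrightarrow\R .$$
On the other hand, the formula $\operatorname{Det}(g)=\det(g\,\varepsilon(g)^{-1})$, where $\det$ is the Fredholm determinant, defines a homomorphism $\operatorname{Det}:K_1(\mathcal{L}^+)\rightarrow\C^*$. Along a smooth path of invertible matrices it satisfies $d\log\operatorname{Det}(g)=\Tr(g^{-1}dg)$. The aim of this section is to show that multiplication by $\gamma_{k-1}$ turns the first map into the second. Signs which depend only on conventions are written as $\pm$.

\subsection{The Chern character with values in differential forms}
Let $\bK(R)$ be the nonconnective $K$-theory spectrum of a unital $\C$-algebra $R$. For a mixed complex $(E,b,B)$ over $\C$, let $\HN(E)$ and $\HP(E)$ be the complexes $E[[u]]$ and $E((u))$ with differential $b+uB$, where $u$ has degree $-2$. We regard them as spectra. The Chern character is a natural transformation $\bK(R)\rightarrow\HN(C(R))$, where $C(R)$ is the Hochschild mixed complex. It is compatible with external products at the level of spectra, that is, it is lax symmetric monoidal \cite{CT,HSS}. On $K_0$ and $K_1$ it is given by the usual formulas \cite[Chapter 8]{Loday}.

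Let $A$ be either $\C$ or $\mathcal{L}^+$, with its trace $\Tr$ (the identity, for $A=\C$). Let $Y$ be a simplex or a torus. We view the complex valued smooth forms on $Y$ as the mixed complex $\Omega(Y)$ with $b=0$ and $B=d$. The formula
\begin{equation}\label{eq HKR}
a_0\otimes\dots\otimes a_r\longmapsto\frac1{r!}\Tr(a_0\,da_1\cdots da_r)
\end{equation}
defines a morphism of mixed complexes $C(C^\infty(Y,A))\rightarrow\Omega(Y)$. We obtain a map
$$\ch:\bK(C^\infty(Y,A))\longrightarrow\HN(\Omega(Y)),$$
natural in $Y$. It sends an idempotent $e$ to $\sum_l\pm\frac{u^l}{l!}\Tr(e\,(de)^{2l})$. If $\dim Y=1$, it sends an invertible matrix $g$ to $\pm\Tr(g^{-1}dg)$.

For $Y$ a point the homotopy of the target is $\C[u]$. So $\ch(\gamma_j)=\kappa_ju^j$ for some $\kappa_j\in\C$, where we view $\gamma_j$ in $K_{-2j}(\mathcal{L}^+)$. On the subalgebra $C^\infty(Y)\otimes\mathcal{L}^+$, the morphism \eqref{eq HKR} is the tensor product of the same morphism for $C^\infty(Y)$ with the trace of $\mathcal{L}^+$. Compatibility with products therefore gives
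\begin{equation}\label{eq mult}
\ch(x\cdot\gamma_j)=\kappa_j\,u^j\ch(x),
\end{equation}
as maps of spectra $\bK(C^\infty(Y))\rightarrow\Sigma^{2j}\HN(\Omega(Y))$, naturally in $Y$.

\begin{lem}\label{lem kappa}
We have $\kappa_j=\pm(2\pi i)^{-j}$.
\end{lem}

\begin{proof}
Apply \eqref{eq mult} to $Y=\mathbb{T}^{2j}$ and $x=z_1\cdots z_{2j}$, whose character is $\pm\frac{dz_1}{z_1}\cdots\frac{dz_{2j}}{z_{2j}}$. Integrate the coefficient of $u^j$ over the torus. By Proposition \ref{prop Bott} we get $\pm(2\pi i)^j=\kappa_j(2\pi i)^{2j}$.
\end{proof}

\subsection{The relative Chern character}
Let $\bK^{\mathrm{sm}}(A)$ be the realization of the simplicial spectrum $\bK(C^\infty(\Delta^\bullet,A))$. By the Poincar\'e lemma, each map $\HP(\C)\rightarrow\HP(\Omega(\Delta^p))$ is an equivalence. We thus have a commutative square
$$\xymatrix{
\bK(A)\ar[r]^{\ch}\ar[d]&\HN(\C)\ar[d]\\
\bK^{\mathrm{sm}}(A)\ar[r]^{\ch}&\HP(\C).}$$
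Let $\mathbf{Q}(A)$ be the cofiber of the left vertical map and let $\partial:\pi_m\mathbf{Q}(A)\rightarrow K_{m-1}(A)$ be the boundary map. The cofiber of the right vertical map has homotopy $\C[u^{\pm1}]/\C[u]$. Taking the coefficient of $u^{-k}$, we obtain for $k\geq1$ a homomorphism
$$\ch_k^{\mathrm{rel}}:\pi_{2k}\mathbf{Q}(A)\longrightarrow\C .$$

\subsubsection*{Computation for $A=\C$}
The realization of $B\GL(C^\infty(\Delta^\bullet))$ is equivalent to $B\mathrm{U}$, which has no odd homotopy. Hence every $x\in K_{2k-1}(\C)$ is the boundary of a class in $\pi_{2k}(B\mathrm{U},B\GL(\C)^+)$. Denote by $\tilde x\in\pi_{2k}\mathbf{Q}(\C)$ the image of such a class, and set
$$\widehat{\ch}_k(x)=(2\pi i)^{-k}\ch_k^{\mathrm{rel}}(\tilde x)\in\C/\Z .$$
This is Karoubi's regulator \cite{Karoubi,CK}. We use the following comparison theorem.

\begin{thm}[\cite{Beilinson}, see \cite{Burgos,Tamme}]\label{thm Beilinson}
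The imaginary part of $\widehat{\ch}_k$ is a nonzero constant multiple of $\reg_k$.
\end{thm}

Since the references use different models of the Chern character, we recall why the choice does not matter. By naturality in commutative algebras, the weight $k$ part of the character restricts on $B\GL_n$ to a class in the hypercohomology $\mathbb{H}^{2k}(B_\bullet\GL_n,\Omega^{\geq k})$ of the simplicial variety $B_\bullet\GL_n$. This group maps isomorphically onto $H^{2k}(B\mathrm{U}(n),\C)$, because $H^p(B_\bullet\GL_n,\Omega^q)=0$ for $p\neq q$ \cite{Bott,Totaro}. So the class is the unique lift of the topological class $\pm(2\pi i)^k\ch_k$. The secondary class which this lift defines on the discrete group $\GL(n,\C)$ is, by definition, Beilinson's regulator.

\subsubsection*{Computation for $A=\mathcal{L}^+$}
Here we need a theorem of Cuntz and Thom \cite{CuT}, in the form given in \cite[Theorem 6.2.1]{CoT}: for $m\leq0$, the functor $R\mapsto K_m(R\widehat\otimes\mathcal{L})$ on complete locally convex algebras is invariant under smooth homotopies. In particular
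\begin{equation}\label{eq CT}
K_m(\mathcal{L})\longrightarrow K_m(C^\infty(\Delta^p,\mathcal{L}))\quad\text{is an isomorphism for }m\leq0 .
\end{equation}

The augmentation and the unit give a natural splitting
$$\bK(C^\infty(Y,\mathcal{L}^+))\simeq\bK(C^\infty(Y))\oplus\bK'(Y),$$
and hence a splitting $\mathbf{Q}(\mathcal{L}^+)\simeq\mathbf{Q}(\C)\oplus\mathbf{Q}'$. Both $\ch$ and $\operatorname{Det}$ are trivial on the first summand, because of our conventions on scalars.

\begin{lem}\label{lem logdet}
For every $y\in\pi_2\mathbf{Q}(\mathcal{L}^+)$ we have $\operatorname{Det}(\partial y)=\exp(\pm\ch_1^{\mathrm{rel}}(y))$, with a sign independent of $y$.
\end{lem}

\begin{proof}
We may assume that $y\in\pi_2\mathbf{Q}'$. The spectrum $\mathbf{Q}'$ is the realization of the simplicial spectrum whose $p$-th term $\mathbf{Q}'_p$ is the cofiber of the split injection $\bK'(\Delta^0)\rightarrow\bK'(\Delta^p)$. We have $\mathbf{Q}'_0=0$. By excision and \eqref{eq CT}, we also have $\pi_m\mathbf{Q}'_p=0$ for all $m\leq0$ and all $p$. The skeletal filtration then shows that $\pi_2\mathbf{Q}'$ is a quotient of $\pi_1\mathbf{Q}'_1$. So $y$ is represented by a smooth path $g(t)$, $t\in[0,1]$, of invertible matrices over $\mathcal{L}^+$, and $\partial y=\pm[g(1)g(0)^{-1}]$.

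The character of the path is the form $\pm\Tr(g^{-1}dg)$, which we write as $d\varphi$. In $\HP(\Omega(\Delta^1))$ it is the boundary of $u^{-1}\varphi$. Hence
$$\ch_1^{\mathrm{rel}}(y)=\pm(\varphi(1)-\varphi(0))=\pm\int_0^1\Tr(g^{-1}dg),$$
and the exponential of the last integral is $\operatorname{Det}(g(1)g(0)^{-1})$.
\end{proof}

\begin{prop}\label{prop reg}
For $k\geq2$ and $x\in K_{2k-1}(\C)$ we have
$$\operatorname{Det}(x\cdot\gamma_{k-1})=\exp\big(\pm2\pi i\,\widehat{\ch}_k(x)\big).$$
In particular $\log|\operatorname{Det}(x\cdot\gamma_{k-1})|=a_k\reg_k(x)$ for a constant $a_k\neq0$.
\end{prop}

\begin{proof}
Multiplication by $\gamma_{k-1}$ is natural in $Y$. It therefore sends $\tilde x$ to a class $y\in\pi_2\mathbf{Q}(\mathcal{L}^+)$ with $\partial y=x\cdot\gamma_{k-1}$. By \eqref{eq mult} and Lemma \ref{lem kappa},
$$\ch_1^{\mathrm{rel}}(y)=\kappa_{k-1}\ch_k^{\mathrm{rel}}(\tilde x)=\pm(2\pi i)^{1-k}\ch_k^{\mathrm{rel}}(\tilde x).$$
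We conclude by Lemma \ref{lem logdet} and Theorem \ref{thm Beilinson}.
\end{proof}

\subsection{Proof of Theorem \ref{thm det}}
Rationally, stable homotopy coincides with reduced homology. So for some integer $q\geq1$ the class $q\alpha$ is the Hurewicz image of a class in $\pi^s_{2k-1}(B\Gamma)$. Let $x\in K_{2k-1}(\C\Gamma)$ be its image under the map $\Sigma^\infty B\Gamma\rightarrow\bK(\C\Gamma)$ induced by the inclusion $\Gamma<\GL(1,\C\Gamma)$.

A representation $\rho$ gives a class $\rho_*x\in K_{2k-1}(M_n(\C))=K_{2k-1}(\C)$. Rationally, it is the image of $q\rho_*\alpha$ under the map
$$\widetilde H_*(B\GL(\C)^+,\Q)=\pi_*^s(B\GL(\C)^+)\otimes\Q\longrightarrow K_*(\C)\otimes\Q .$$
This map is left inverse to the Hurewicz map, and its kernel is spanned by the Pontryagin products of classes of positive degree. By \eqref{eq additive}, $b_k$ vanishes on such products. Therefore
\begin{equation}\label{eq assembly}
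\reg_k(\rho_*x)=q\,\langle\rho^*b_k,\alpha\rangle .
\end{equation}

The product $x\cdot\gamma_{k-1}$ lies in $K_1(\C\Gamma\otimes\J_{k-1}^+)$, where the tensor product is the algebraic one. Represent it by an invertible matrix $V$ and put $U=V\varepsilon(V)^{-1}$. A matrix with entries in $\J_{k-1}$ is an operator of class $\J_{k-1}$ on a finite sum of Hilbert spaces, so $U$ and $U^{-1}$ have the required form. For every $\rho$, the matrix $\rho(V)$ represents $(\rho_*x)\cdot\gamma_{k-1}$. By Proposition \ref{prop reg} and \eqref{eq assembly},
$$\log|\det\rho(U)|=\log|\operatorname{Det}\rho(V)|=a_k\,q\,\langle\rho^*b_k,\alpha\rangle,$$
which proves the theorem.\qed

\section{Milnor--Wood inequalities}\label{sec ineq}

\subsection{Proof of Theorem \ref{thm MW}(1)}\label{sub fixed}

\begin{lem}\label{lem count}
For $T\in\J_{k-1}$ there is a constant $C$ such that for all $n$ and all $g\in\GL(n,\C)$,
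$$\log\det(1+|g\otimes T|)\leq C\big(n+\ell_k(g)^k\big).$$
\end{lem}

\begin{proof}
The function $\nu_T$ vanishes near $-\infty$ and is $O(t^{k-1})$ near $+\infty$. So for $\lambda\in\R$ we have
$$\sum_i\log\big(1+e^\lambda s_i(T)\big)=\int_\R\frac{\nu_T(t)\,dt}{1+e^{t-\lambda}}\leq C(1+|\lambda|^k).$$
The singular values of $g\otimes T$ are the products $s_l(g)s_i(T)$, and it remains to sum over $\lambda=\log s_l(g)$, $1\leq l\leq n$.
\end{proof}

Apply Theorem \ref{thm det} to $\Gamma=\pi_1(M)$ and to the image $\alpha$ of $[M]$. For trace class operators $X_1,\dots,X_r$, the inequality of Rotfel'd and Seiler--Simon \cite{SS} states that
$$|\det(1+X_1+\dots+X_r)|\leq\prod_{i=1}^r\det(1+|X_i|).$$
Together with Lemma \ref{lem count}, it gives
$$a\,\langle\rho^*b_k,[M]\rangle\leq C\sum_{g\,:\,T_g\neq0}\big(n+\ell_k(\rho(g))^k\big).$$
The same argument for $U^{-1}$ bounds the opposite of the left-hand side. The finitely many elements $g$ which occur do not depend on $\rho$. Writing them as words in $S$ and using the subadditivity of $\ell_k$ finishes the proof.\qed

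\subsection{Arbitrary cycles}\label{sub cycles}
We now remove the dependence of the constant on the manifold. Put $d=2k-1$. For a simplex $\sigma=(g_0,\dots,g_d)$ of the homogeneous bar complex of the discrete group $\GL(n,\C)$, set
$$W(\sigma)=n+(\diam_k\sigma)^k .$$

\begin{prop}\label{prop cycles}
There is a constant $C$, depending only on $k$, such that every real $d$-cycle $z=\sum a_\sigma\sigma$ of $\GL(n,\C)$ satisfies
$$|\langle b_k,z\rangle|\leq C\sum|a_\sigma|\,W(\sigma).$$
\end{prop}

The proof uses Gaifullin's theorem \cite{Gaifullin} that all cycles are realized, up to a multiple, by finite covers of one manifold. We recall his construction, since we have to keep track of the weights.

\begin{proof}
A real cycle is a limit of rational cycles with the same support. By homogeneity we may thus assume that $z=\sum_{i=1}^m\pm\sigma_i$, with repetitions allowed, and we have to bound $|\langle b_k,z\rangle|$ by $C\sum_iW(\sigma_i)$.

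Gluing the simplices along pairs of cancelling faces gives a complex $Z$ with a fundamental cycle $[Z]$ and a flat bundle $E$ of rank $n$, such that $\langle b_k(E),[Z]\rangle=\langle b_k,z\rangle$. The fibers at the vertices are identified with $\C^n$, and the parallel transport along an edge of $\sigma_i$ has $\ell_k$-length at most $\diam_k\sigma_i$.

Let $\mathcal{F}$ be the set of the $(d+1)!\,m$ top simplices of the barycentric subdivision. We view $F\in\mathcal{F}$ as a map $\Delta^d\rightarrow Z$ sending the vertex $a$ to the barycenter of a face of dimension $a$. It lies in one of the $\sigma_i$, which we denote by $\sigma_F$, and it has a sign $\epsilon(F)$ such that $\sum\epsilon(F)F$ represents $[Z]$. We trivialize $F^*E$ using the first vertex of $\sigma_F$. If $F$ and $F'$ agree at a point of $\Delta^d$, then the two trivializations differ there by the product of a transport along an edge of $\sigma_F$ and a transport along an edge of $\sigma_{F'}$. So the transition matrix $g_{F,F'}$ satisfies
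\begin{equation}\label{eq transition}
\ell_k(g_{F,F'})\leq\diam_k\sigma_F+\diam_k\sigma_{F'} .
\end{equation}

\smallskip\noindent\emph{The manifold.}
Let $\Pi$ be the $d$-dimensional permutohedron. Its facets $\Pi_I$ are indexed by the nonempty proper subsets $I$ of $\{0,\dots,d\}$, and a family of facets intersects exactly when the indices form a chain. Let $e_1,\dots,e_d$ be the standard basis of $(\Z/2)^d$. The quotient $M$ of $(\Z/2)^d\times\Pi$ by the relations $(h,x)\sim(h+e_{|I|},x)$, for $x\in\Pi_I$, is a closed connected manifold which depends only on $d$. It is oriented by giving the tile $h$ the sign $(-1)^{|h|}$.

Let $\Delta_I$ be the face of $\Delta^d$ spanned by $I$. Define a simplicial map $\psi:\Pi\rightarrow\Delta^d$ between the barycentric subdivisions as follows. The center goes to the center, and the barycenter of the face indexed by $I_1\subsetneq\dots\subsetneq I_r$ goes to the barycenter of $\Delta_{I_1}$. Then $\psi(\Pi_I)\subset\Delta_I$, and each top simplex of the target is covered exactly once. We orient $\Pi$ so that $\psi$ has degree one.

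\smallskip\noindent\emph{The cover.}
Let $\mathcal{P}_I$ be the set of sign-reversing involutions $\lambda$ of $\mathcal{F}$ such that $F$ and $\lambda F$ agree on $\Delta_I$ for every $F$. It is nonempty: for $a\notin I$, it contains the involution which crosses the face opposite to the vertex $a$. If $J\subset I$, then conjugation by an element of $\mathcal{P}_I$ preserves $\mathcal{P}_J$. Set
$$\mathcal{V}=\Big\{(F,(\lambda_J)_J,h)\in\mathcal{F}\times\prod_J\mathcal{P}_J\times(\Z/2)^d\ \Big|\ \epsilon(F)=(-1)^{|h|}\Big\}.$$
Let $\phi_I$ be the involution of $\mathcal{V}$ which replaces $F$ by $\lambda_IF$, replaces $\lambda_J$ by $\lambda_I\lambda_J\lambda_I$ for all $J\subset I$, and replaces $h$ by $h+e_{|I|}$. For $I\subsetneq I'$ the involutions $\phi_I$ and $\phi_{I'}$ commute. Indeed, both composites send $F$ to $\lambda_{I'}\lambda_IF$, conjugate $\lambda_J$ by $\lambda_{I'}\lambda_I$ if $J\subset I$, and conjugate it by $\lambda_{I'}$ if $J\subset I'$ and $J\not\subset I$.

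Let $\widehat M$ be the quotient of $\mathcal{V}\times\Pi$ by the relations $(v,x)\sim(\phi_Iv,x)$, for $x\in\Pi_I$. The involutions of a chain of length $r$ generate a group $(\Z/2)^r$ which acts freely on the coordinate $h$. Hence the projection $\widehat M\rightarrow M$ is a covering, of degree $|\mathcal{V}|/2^d$. Write $F_v$ for the first coordinate of $v$ and $\sigma_v$ for $\sigma_{F_v}$. The formula $f(v,x)=F_v(\psi(x))$ defines a map $f:\widehat M\rightarrow Z$. Every $F$ occurs for the same number $q=|\mathcal{V}|/|\mathcal{F}|$ of elements $v$, so $f_*[\widehat M]=q[Z]$.

\smallskip\noindent\emph{The estimate.}
Let $\rho:\pi_1(M)\rightarrow\GL(N,\C)$ be the holonomy of the direct image of $f^*E$ on $M$, where $N=n|\mathcal{V}|/2^d$. On a finite cover of $M$ over which $\widehat M$ is trivial, the direct image splits as the sum of the bundles on the sheets. So \eqref{eq additive} gives
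$$\langle\rho^*b_k,[M]\rangle=\langle b_k(f^*E),[\widehat M]\rangle=q\,\langle b_k,z\rangle .$$
The direct image is trivialized over each tile of $M$. The transition matrix across a facet $\Pi_I$ is the product of a permutation matrix and a block diagonal matrix with blocks $g_{F_v,F_{\phi_Iv}}$. By \eqref{eq transition}, the $k$-th power of its $\ell_k$-length is at most $2^k\sum_{v\in\mathcal{V}}(\diam_k\sigma_v)^k$. Fix, independently of $z$, a finite generating set $S$ of $\pi_1(M)$ represented by loops crossing the facets transversally. Then
$$N+\sum_{s\in S}\ell_k(\rho(s))^k\leq C\sum_{v\in\mathcal{V}}W(\sigma_v)=C\,q\,(d+1)!\sum_{i=1}^mW(\sigma_i),$$
with $C$ depending only on $k$. We apply Theorem \ref{thm MW}(1) to $M$ and divide by $q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm cocycle} and of Theorem \ref{thm growth}(1)}\label{sub cocycle}
Let $G=\SL(n,\C)$ and let $c_0$ be a continuous cocycle representing $b_k$. Duality applied to Proposition \ref{prop cycles} only gives a cocycle of the discrete group. To obtain a measurable one we transfer from a dense subgroup, which moves the vertices of a simplex by an amount independent of $n$.

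Let $\Gamma$ be an irreducible cocompact lattice in $G\times G$, for instance the group of elements of reduced norm one in an order of a central division algebra of degree $n$ over $\Q(e^{\pi i/4})$. Its image under the first projection $p$ is dense in $G$.

\subsubsection*{A cocycle on $\Gamma$}
Endow the real $d$-chains of $\Gamma$ with the $\ell^1$-norm weighted by $W(p(\sigma))$. By Proposition \ref{prop cycles}, the restriction of $p^*c_0$ to the cycles has norm at most $C$. By the Hahn--Banach theorem it extends to a cochain $c_1$ of $\Gamma$ with
$$|c_1(\sigma)|\leq C\,W(p(\sigma)).$$
Since $c_1-p^*c_0$ vanishes on all cycles, it is a coboundary.

\subsubsection*{Transfer to $G$}
Let $\mathcal{N}=\{g\in G\mid\ell(g)<1\}$. By density, the $\Gamma$-translates of $\mathcal{N}\times G$ cover $G\times G$. As $\Gamma$ is cocompact, it has a relatively compact Borel fundamental domain $D\subset\mathcal{N}\times G$, which we give measure one. For $y\in G\times G$ and $g\in G$, define $r_y(g)\in\Gamma$ by the condition $y\cdot(g,e)\in r_y(g)D$. For a cochain $\varphi$ of $\Gamma$ put
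$$T\varphi(g_0,\dots,g_l)=\int_D\varphi\big(r_y(g_0),\dots,r_y(g_l)\big)\,dy .$$
The integrand is a function on $\Gamma\backslash(G\times G)$, so $T\varphi$ is $G$-invariant. When $y\in D$ and the $g_i$ stay in a compact set, the integrand takes finitely many values. Thus $T$ is a chain map into the locally bounded Borel cochains of $G$, and $Tc_1$ is cohomologous to $Tp^*c_0$. The latter is cohomologous to $c_0$, by means of the prism cochain
$$\int_D\sum_{i=0}^{d-1}(-1)^ic_0\big(p(y)g_0,\dots,p(y)g_i,\,p(r_y(g_i)),\dots,p(r_y(g_{d-1}))\big)\,dy .$$
So $Tc_1$ represents $b_k$.

The element $p(r_y(g))^{-1}p(y)g$ lies in $\mathcal{N}$, and hence has $\ell_k$-length at most $n^{1/k}$. Therefore
$$|Tc_1(\sigma)|\leq C\big(n+(\diam_k\sigma+2n^{1/k})^k\big)\leq C'\,W(\sigma),$$
where $C'$ depends only on $k$.

\subsubsection*{Conclusion}
Average $Tc_1(g_0h_0,\dots,g_dh_d)$ over independent elements $h_i$ distributed according to a continuous probability density with compact support in $\mathcal{N}$. The result is a continuous cocycle. The same prism argument shows that its class is unchanged, and the same estimate shows that it is bounded by $C_kW$. Alternation changes neither the class nor the bound. This proves Theorem \ref{thm cocycle}, the second inequality there being a consequence of $\ell_k^k\leq n\,\ell^k$.

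In particular $b_k/n$ has a continuous representative bounded by $C_k(1+\diam\sigma)^k$ on $\SL(n,\C)$, and by restriction on $\SL(n,\R)$. The diameter of a face is at most that of the simplex. So the cup product of these representatives for a monomial of weight $w'$ is bounded by a constant multiple of $(1+\diam\sigma)^{w'}$, uniformly in $n$. Summing over the monomials of $P$ proves Theorem \ref{thm growth}(1).\qed

\begin{thebibliography}{KRS26b}

\bibitem[AM13]{AM} T.~Austin and C.~C.~Moore, \emph{Continuity properties of measurable group cohomology}, Math. Ann. \textbf{356} (2013), 885--937.

\bibitem[BBI18]{BBI} M.~Bucher, M.~Burger and A.~Iozzi, \emph{The bounded Borel class and 3-manifold groups}, Duke Math. J. \textbf{167} (2018), 3129--3169.

\bibitem[Bei85]{Beilinson} A.~A.~Beilinson, \emph{Higher regulators and values of $L$-functions}, J. Soviet Math. \textbf{30} (1985), 2036--2070.

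\bibitem[BM12]{BM} M.~Bucher and N.~Monod, \emph{The norm of the Euler class}, Math. Ann. \textbf{353} (2012), 523--544.

\bibitem[BMZ17]{BMZ} J.-M.~Bismut, X.~Ma and W.~Zhang, \emph{Asymptotic torsion and Toeplitz operators}, J. Inst. Math. Jussieu \textbf{16} (2017), 223--349.

\bibitem[Bor74]{Borel} A.~Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 235--272.

\bibitem[Bot73]{Bott} R.~Bott, \emph{On the Chern--Weil homomorphism and the continuous cohomology of Lie groups}, Adv. Math. \textbf{11} (1973), 289--303.

\bibitem[BS22]{BS} M.~Bucher and A.~Savini, \emph{Some explicit cocycles on the Furstenberg boundary for products of isometries of hyperbolic spaces and $\mathrm{SL}(3,\mathbb{K})$}, arXiv:2209.10331.

\bibitem[Bur02]{Burgos} J.~I.~Burgos Gil, \emph{The regulators of Beilinson and Borel}, CRM Monograph Series 15, Amer. Math. Soc., 2002.

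\bibitem[CK88]{CK} A.~Connes and M.~Karoubi, \emph{Caract\`ere multiplicatif d'un module de Fredholm}, $K$-Theory \textbf{2} (1988), 431--463.

\bibitem[C\O03]{CO} J.-L.~Clerc and B.~\O rsted, \emph{The Gromov norm of the Kaehler class and the Maslov index}, Asian J. Math. \textbf{7} (2003), 269--295.

\bibitem[CiT12]{CT} D.-C.~Cisinski and G.~Tabuada, \emph{Symmetric monoidal structure on non-commutative motives}, J. $K$-Theory \textbf{9} (2012), 201--268.

\bibitem[CoT08]{CoT} G.~Corti\~nas and A.~Thom, \emph{Comparison between algebraic and topological $K$-theory of locally convex algebras}, Adv. Math. \textbf{218} (2008), 266--307.

\bibitem[CuT06]{CuT} J.~Cuntz and A.~Thom, \emph{Algebraic $K$-theory and locally convex algebras}, Math. Ann. \textbf{334} (2006), 339--371.

\bibitem[DlC23]{DlC} C.~De la Cruz Mengual, \emph{The degree-three bounded cohomology of complex Lie groups of classical type}, arXiv:2304.00607.

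\bibitem[DT87]{DT} A.~Domic and D.~Toledo, \emph{The Gromov norm of the Kaehler class of symmetric domains}, Math. Ann. \textbf{276} (1987), 425--432.

\bibitem[Gai08]{Gaifullin} A.~A.~Gaifullin, \emph{The manifold of isospectral symmetric tridiagonal matrices and realization of cycles by aspherical manifolds}, Proc. Steklov Inst. Math. \textbf{263} (2008), 38--56.

\bibitem[GHV76]{GHV} W.~Greub, S.~Halperin and R.~Vanstone, \emph{Connections, curvature, and cohomology}, Vol.~III, Academic Press, 1976.

\bibitem[HSS17]{HSS} M.~Hoyois, S.~Scherotzke and N.~Sibilla, \emph{Higher traces, noncommutative motives, and the categorified Chern character}, Adv. Math. \textbf{309} (2017), 97--154.

\bibitem[Kar87]{Karoubi} M.~Karoubi, \emph{Homologie cyclique et $K$-th\'eorie}, Ast\'erisque \textbf{149} (1987).

\bibitem[KRS26a]{KRSsurj} A.~Kupers, D.~Rudenko and I.~Sierra, \emph{On the surjectivity conjectures of Dupont and Monod}, arXiv:2609.03963.

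\bibitem[KRS26b]{KRSinj} A.~Kupers, D.~Rudenko and I.~Sierra, \emph{On the injectivity conjecture of Monod}, arXiv:2612.22720.

\bibitem[Lod98]{Loday} J.-L.~Loday, \emph{Cyclic homology}, 2nd ed., Grundlehren Math. Wiss. 301, Springer, 1998.

\bibitem[SS75]{SS} E.~Seiler and B.~Simon, \emph{An inequality among determinants}, Proc. Nat. Acad. Sci. U.S.A. \textbf{72} (1975), 3277--3278.

\bibitem[Tam12]{Tamme} G.~Tamme, \emph{Karoubi's relative Chern character and Beilinson's regulator}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{45} (2012), 601--636.

\bibitem[Tot18]{Totaro} B.~Totaro, \emph{Hodge theory of classifying stacks}, Duke Math. J. \textbf{167} (2018), 1573--1621.

\bibitem[Wei13]{Weibel} C.~A.~Weibel, \emph{The $K$-book}, Graduate Studies in Mathematics 145, Amer. Math. Soc., 2013.

\bibitem[Wod94]{Wod} M.~Wodzicki, \emph{Algebraic $K$-theory and functional analysis}, First European Congress of Mathematics, Vol.~II, Progr. Math. 120, Birkh\"auser, 1994, 485--496.

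\bibitem[Yu17]{Yu} G.~Yu, \emph{The Novikov conjecture for algebraic $K$-theory of the group algebra over the ring of Schatten class operators}, Adv. Math. \textbf{307} (2017), 727--753.

\end{thebibliography}

\end{document}
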